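\documentclass[11pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Pt}{\mathsf{P}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\FPT}{\mathsf{FPT}}
\newcommand{\WP}{\mathsf{W[P]}}
\DeclareMathOperator{\cw}{\mathsf{cw}}
\DeclareMathOperator{\lcw}{\mathsf{lcw}}
\DeclareMathOperator{\nw}{\mathsf{nw}}
\DeclareMathOperator{\wt}{\mathsf{wt}}

\makeatletter
\renewcommand\subparagraph{\@startsection{subparagraph}{5}{0pt}%
  {3.25ex \@plus1ex \@minus .2ex}{-1em}{\normalfont\normalsize\bfseries}}
\makeatother

\title{Clique-width is hard to approximate within a polynomial factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

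\begin{document}

\maketitle

\begin{abstract}
Efficient parameterized algorithms for modular-width compute their own decomposition in linear time. Their counterparts for the more general parameter clique-width usually expect a $k$-expression as part of the input. We show that even a very rough substitute for such an expression is hard to find. For every $\varepsilon>0$, unless $\FPT=\WP$, no polynomial-time algorithm distinguishes $n$-vertex graphs of clique-width at most $n^{1/2+\varepsilon}$ from those of clique-width at least $n^{1-\varepsilon}$. Hence clique-width cannot be approximated within a factor of $n^{1/2-\varepsilon}$, and one cannot compute $k^{2-\varepsilon}$-expressions for graphs of clique-width $k$. Assuming only $\Pt\neq\NP$, we exclude the factor $2^{(\log n)^{1-\varepsilon}}$.

The best previous lower bound, due to Bonnet (2026), excludes constant factors. Our results separate clique-width from treewidth, which has an $\Oh(\sqrt{\log n})$-approximation. They also hold for linear clique-width, NLC-width, and module-width. The proof rests on a simulation of monotone circuits by vertex orderings.
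\end{abstract}

\section{Introduction}

When the worst-case running time for a problem resists improvement, one can still hope to be faster on inputs that have some structure. The ``FPT in P'' program of Giannopoulou et al.~\cite{GMN17} pursues this for problems that are already solvable in polynomial time. It asks for time bounds such as $\Oh(k^c(n+m))$, where $k$ measures the structure of a graph with $n$ vertices and $m$ edges. Kratsch and Nelles~\cite{KN18} obtained such bounds for matching, triangle counting, and cut problems with $k$ being the modular-width. Several of their algorithms are \emph{adaptive}: they are never slower than the best general algorithm, and they are faster whenever $k=o(n)$. Their paper ends by asking which other parameters permit this.

A bound of this kind needs an algorithm that exploits a decomposition, and it needs the decomposition. For modular-width the second requirement costs nothing, since the modular decomposition can be found in linear time~\cite{TCHP08}. For treewidth it costs little. Polynomial time suffices for width $\Oh(k\sqrt{\log k})$~\cite{FHL08}, and Fomin et al.~\cite{FLPSW18} reach width $\Oh(k^2)$ in time $k^{\Oh(1)}n\log n$.

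The natural next parameter is \emph{clique-width}, which is bounded whenever modular-width or treewidth is. Here the first requirement has been met for several problems. Triangles can be counted in time $\Oh(k^2(n+m))$~\cite{CDP19}, and vertex-weighted all-pairs shortest paths can be computed in time $\Oh(k^2n^2)$~\cite{KN20}. These algorithms must be given a $k$-expression, however, and Coudert et al.~\cite{CDP19} identify this as their bottleneck. The standard way to obtain an expression goes through rank-width~\cite{OS06,KS24} and may use $2^{k+1}-1$ labels, which is useless once $k$ exceeds $\log n$. On the other hand, the known lower bounds left room for a polynomial-time algorithm that loses only a logarithmic factor, as for treewidth. Such an algorithm would make expressions of nearly optimal width available for every graph. We show that it does not exist, under standard assumptions.

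\subparagraph{Our work.}
\begin{table}
\centering
\begin{tabular}{l|l|l}
\multicolumn{1}{c|}{\bfseries Excluded in polynomial time} & \multicolumn{1}{c|}{\bfseries Assumption} & \multicolumn{1}{c}{\bfseries Reference}\\ \hline
constant additive error & $\Pt\neq\NP$ & Fellows et al.~\cite{FRRS09}\\
constant factor & Small Set Expansion & Yamazaki~\cite{Yamazaki18}\\
constant factor & $\Pt\neq\NP$ & Bonnet~\cite{Bonnet26}\\ \hline
factor $2^{(\log n)^{1-\varepsilon}}$ & $\Pt\neq\NP$ & Theorem~\ref{thm:np}\\
factor $n^{1/2-\varepsilon}$ & $\FPT\neq\WP$ & Corollary~\ref{cor:ratio}\\
$k^{2-\varepsilon}$ labels & $\FPT\neq\WP$ & Corollary~\ref{cor:ratio}\\
$n^{1-\varepsilon}$ labels when $k\leq n^{1/2+\varepsilon}$ & $\FPT\neq\WP$ & Theorem~\ref{thm:main}
\end{tabular}
\caption{Lower bounds for approximating the clique-width $k$ of an $n$-vertex graph. Our results hold for every fixed $\varepsilon>0$.}\label{table:overview}
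\end{table}
Table~\ref{table:overview} compares our results with earlier ones. The main result, Theorem~\ref{thm:main}, says that graphs of clique-width at most $n^{1/2+\varepsilon}$ cannot be told apart in polynomial time from graphs of clique-width at least $n^{1-\varepsilon}$, unless $\FPT=\WP$. The assumption $\FPT\neq\WP$ follows from $\FPT\neq\mathsf{W[1]}$, and hence from the Exponential Time Hypothesis. The theorem remains true if the algorithm also receives a rank-decomposition of width at most $n^{\varepsilon}$. So the difficulty does not lie in finding cuts of low rank.

Every graph has a trivial expression with $n$ labels. Theorem~\ref{thm:main} shows that for clique-width $n^\alpha$ with $\alpha>1/2$ this is essentially the best expression one can count on finding. An algorithm that first computes an expression can therefore not be guaranteed any polynomial saving in the width throughout this range, in sharp contrast to modular-width. For clique-width $n^\alpha$ with $0<\alpha\leq 1/2$ we show that an almost quadratic loss is unavoidable (Corollary~\ref{cor:regimes}). Changing the parameter does not help either: by Corollary~\ref{cor:ratio}, no polynomial-time computable parameter lies between $\cw$ and $\cw^{2-\varepsilon}$. Under the weaker assumption $\Pt\neq\NP$ we exclude every factor $2^{(\log n)^{1-\varepsilon}}$, and in particular every polylogarithmic factor (Theorem~\ref{thm:np}).

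All results come from one reduction (Theorem~\ref{thm:reduction}). It turns the minimum number of true inputs that satisfy a monotone circuit into a number of labels. Up to a logarithmic factor, clique-width is the cost of the best vertex ordering, where a prefix pays for the distinct neighborhoods that its vertices have in the remainder. This cost can be exponential in the number of remaining vertices that it depends on. We use this to build blocks of vertices that are expensive to place before certain other blocks. A block for an OR gate costs about $\sqrt{P}$ if one of its two predecessors is missing, and about $P$ if both are. One more block closes the circuit into a cycle. It cannot be placed before the output, and until it is placed every true input occupies labels of its own. Finally, we substitute the circuit into itself $d$ times. This raises the number of true inputs to the $d$-th power and makes the cost of the wires negligible.

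\subparagraph{Related work.}
Fellows et al.~\cite{FRRS09} proved that computing clique-width is $\NP$-hard. Constant-factor approximations were excluded by Yamazaki~\cite{Yamazaki18} under the Small Set Expansion Hypothesis, and very recently by Bonnet~\cite{Bonnet26} under $\Pt\neq\NP$. Bonnet's reduction applies simultaneously to treewidth and several other width parameters. A reduction that covers treewidth cannot give our bounds, in view of~\cite{FHL08}. On the algorithmic side, Oum and Seymour~\cite{OS06} gave the first fixed-parameter approximation. Korhonen and Soko{\l}owski~\cite{KS24} compute a $(2^{k+1}-1)$-expression in time $f(k)n^{1+o(1)}+\Oh(m)$. Some recent algorithms for distances and matrix products on dense graph classes need no given decomposition~\cite{BGKM26,BDPST26}.

The description of linear clique-width by vertex orderings is due to Gurski~\cite{Gurski06}. Corneil and Rotics~\cite{CR05} used vertices with exponentially many neighborhoods in a small set to separate clique-width from treewidth, and our blocks exploit the same effect. The problem of satisfying a monotone circuit or formula with few true inputs was studied by Alekhnovich et al.~\cite{ABMP01} and by Dinur and Safra~\cite{DS04}. Substituting a circuit into itself is a known way to amplify gaps for it; see Alekhnovich and Razborov~\cite{AR08}. Our Lemma~\ref{lem:gap} adapts the hashing argument by which Marx~\cite{Marx13} proved its parameterized inapproximability. We combine that argument with the polynomial set systems of Nisan and Wigderson~\cite{NW94}, in the spirit of Umans' use of dispersers~\cite{Umans99}. The new contribution is the passage from circuits to clique-width.

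\subparagraph{Organization.}
Section~\ref{sec:prelim} fixes notation and relates clique-width to vertex orderings. Section~\ref{sec:reduction} contains the reduction from monotone circuits. The lower bounds are derived in Section~\ref{sec:hardness}, and Section~\ref{sec:conclusion} lists open problems.

\section{Preliminaries}\label{sec:prelim}

Graphs are finite, simple, and undirected, and $N(v)$ is the set of neighbors of $v$. We write $[h]=\{1,\ldots,h\}$. Logarithms have base two.

\subparagraph{Clique-width.}
A \emph{$k$-expression} builds a graph whose vertices carry labels from $[k]$. It may create a single labeled vertex, take the disjoint union of two labeled graphs, add all edges between two distinct labels, and change all occurrences of one label into another. The \emph{clique-width} $\cw(G)$ is the least $k$ for which some $k$-expression builds $G$~\cite{CO00}. The \emph{linear clique-width} $\lcw(G)$ is defined in the same way, except that one operand of every union must be a single vertex. NLC-width and module-width are within a factor of two of clique-width~\cite{Johansson98,Rao08}, so our lower bounds carry over to them.

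\begin{definition}
Let $G=(V,E)$ be a graph and let $X\subseteq V$. The \emph{trace} of a vertex $v\in X$ with respect to $X$ is the set $N(v)\setminus X$. We denote by $\mu(X)$ the number of distinct traces of vertices in $X$. The \emph{neighborhood-width} $\nw(G)$ is the minimum, over all orderings of $V$, of the largest value $\mu(X)$ for a prefix $X$ of the ordering.
\end{definition}

The following relations are known (see~\cite{Gurski06} for the last one). We include the short proof.

\begin{lemma}\label{lem:widths}
Every graph $G$ with $n\geq 2$ vertices satisfies $\nw(G)/\log n\leq\cw(G)\leq\lcw(G)\leq\nw(G)+1$.
\end{lemma}

\begin{proof}
The unions of a $k$-expression form a rooted binary tree whose leaves are the vertices of $G$. Vertices that share a label in a subexpression receive the same neighbors outside of it. Hence the set $Y$ of leaves below any node has $\mu(Y)\leq k$. Order the leaves so that, at every node, a child with the larger number of leaves comes first. Let $X$ be a proper prefix, and follow the path from the root to the first leaf outside $X$. Then $X$ is the union of the leaf sets of the first children at those nodes where the path enters the second child. Each such step at least halves the number of leaves, so there are at most $\log n$ of these sets. For $v\in Y\subseteq X$, the trace with respect to $Y$ determines the trace with respect to $X$. Thus $\mu(X)\leq k\log n$. Together with $\mu(V)=1$, this proves the first inequality.

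The second inequality is trivial. For the third, build $G$ along an optimal ordering, and maintain that two vertices of the current prefix share a label exactly if they have the same trace. Give the next vertex an unused label. It is adjacent to all or none of the vertices of each old label, so its edges can be added. Equal traces remain equal when the prefix grows, so merging labels restores the invariant.
\end{proof}

The \emph{cut-rank} of a set $X\subseteq V$ is the rank over $\F_2$ of the adjacency matrix between $X$ and $V\setminus X$. An ordering in which all prefixes have cut-rank at most $r\geq1$ is a special rank-decomposition of width at most $r$~\cite{OS06}.

\subparagraph{Monotone circuits.}
A \emph{circuit} $\Phi$ is an acyclic digraph whose sources are called \emph{inputs} and whose other nodes are called \emph{gates}. A gate is either an AND gate with at least one predecessor or an OR gate with exactly two distinct predecessors. One gate is the \emph{output}. The \emph{size} $|\Phi|$ is the number of nodes. Every monotone circuit or formula that computes a nonconstant function can be brought into this form in polynomial time. The \emph{weight} of an assignment is its number of true inputs, and $\wt(\Phi)$ is the minimum weight of an assignment that makes the output true. If $\Phi$ has $A$ inputs, then $1\leq\wt(\Phi)\leq A$. We use two known hardness results.

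\begin{theorem}[\cite{ADF95}, see also~\cite{FG06}]\label{thm:wp}
Given a circuit $\Gamma$ and an integer $t$, deciding whether $\wt(\Gamma)\leq t$ is $\WP$-complete with parameter $t$.
\end{theorem}

\begin{theorem}[\cite{DS04}]\label{thm:ds}
For every $\delta>0$, it is $\NP$-hard to approximate the value $\wt(\Phi)$ of a given circuit $\Phi$ within a factor of $2^{(\log|\Phi|)^{1-\delta}}$.
\end{theorem}

\section{From Monotone Circuits to Clique-Width}\label{sec:reduction}

In this section we construct, from a circuit $\Phi$, a graph whose clique-width reflects the $d$-th power of $\wt(\Phi)$. If $d=1$, or if $\wt(\Phi)$ is at least the square root of the number of inputs, then the two bounds in~(b) below differ only by the factor $4dh\log n$.

\begin{theorem}\label{thm:reduction}
Let $\Phi$ be a circuit of size $N$ with $A$ inputs, and let $d\geq1$ be an integer. Put $W=N^3$, and let $h$ be the least even integer with $2^h>WA^d$. One can construct a graph $G$ on $n$ vertices, in time polynomial in $n$, such that the following holds with $s=\wt(\Phi)$.
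\begin{enumerate}
\item[(a)] $WA^d\leq n\leq 9dh\,NWA^d$.
\item[(b)] $\displaystyle \frac{Ws^d}{\log n}\leq\cw(G)\leq\lcw(G)\leq 4dh\,Ws\cdot\max\{s,\sqrt{A}\}^{d-1}$.
\item[(c)] The construction also yields an ordering of $V(G)$ whose prefixes have cut-rank at most $3dhN$.
\end{enumerate}
\end{theorem}

\subparagraph{Construction.}
We first describe a digraph of \emph{blocks}. Let $T$ be the complete $A$-ary tree of depth $d$. Its leaves have \emph{height} $0$ and its root has height $d$. Each leaf carries one \emph{input block}. Each inner node carries one \emph{gate block} for every gate of $\Phi$. The \emph{output block} of a leaf is its input block, and the output block of an inner node is its block for the output gate. Let $R$ be the output block of the root.

For every inner node $x$ and every arc $u\to g$ of $\Phi$, we add an arc that ends in the block of $g$ at $x$. If $u$ is a gate, this arc starts in the block of $u$ at $x$. If $u$ is the $a$-th input, it starts in the output block of the $a$-th child of $x$. We add one further block $Z$, an arc $R\to Z$, and an arc from $Z$ to every input block. Note that any two blocks are joined by at most one arc.

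Next, every block $B$ gets a set of \emph{codes} $C_B\subseteq\{0,1\}^h$, and every arc gets a \emph{mask}, which is a subset of $[h]$. For $j\in[d]$, let $b_j$ be the least integer with $4^{b_j}>WA^j$. Thus
\begin{equation}\label{eq:bj}
WA^j<4^{b_j}\leq 4WA^j\qquad\text{and}\qquad 2b_j\leq 2b_d=h.
\end{equation}
\begin{itemize}
\item Each of the $A^d$ input blocks gets $W$ codes, and no code is used by two input blocks. This is possible as $2^h>WA^d$. The arc from $Z$ to an input block has mask $[h]$.
\item A gate block at height $j$ gets all $4^{b_j}$ codes that are zero outside of $[2b_j]$. For an AND gate, every incoming arc has mask $[2b_j]$. For an OR gate, one incoming arc has mask $[b_j]$ and the other has mask $[2b_j]\setminus[b_j]$.
\item The block $Z$ gets all $2^h$ codes, and the arc $R\to Z$ has mask $[h]$.
\end{itemize}

\begin{definition}\label{def:graph}
The graph $G$ has a vertex $(B,c,i)$ for every block $B$, every code $c\in C_B$, and every \emph{color} $i\in[h]$. For each arc $B'\to B$ with mask $M$, the vertices $(B',c',i')$ and $(B,c,i)$ are adjacent if and only if $i'\in M$ and $c_{i'}=1$. There are no other edges.
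\end{definition}

We identify a block with its set of vertices. The neighbors of a vertex in the predecessors of its block depend only on its code, and its neighbors in the successors depend only on its color.

\subparagraph{Lower bound.}
Fix a set $X\subseteq V(G)$. We call a block $B$ \emph{lit} if there is a color $i$ such that $X$ contains $(B,c,i)$ for all $c\in C_B$, and \emph{dark} otherwise. A dark block has a vertex of every color outside $X$. Definition~\ref{def:graph} therefore gives the following property.
\begin{quote}
$(\ast)$\quad Let $B'$ be dark, and let $i'$ be in the mask of an arc $B'\to B$. Then some vertex of $B'\setminus X$ is adjacent to exactly those vertices $(B,c,i)$ of $B$ that have $c_{i'}=1$.
\end{quote}
For a node $x$ of $T$, let $D_x$ be the union of all blocks at $x$ and at its descendants. If $y$ and $y'$ are distinct siblings, then $G$ has no edge between $D_y$ and $D_{y'}$.

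\begin{lemma}\label{lem:lit}
Suppose that $Z$ is dark. Let $x$ be a node of height $j$ whose output block is lit. Then there is a set $U_x\subseteq X\cap D_x$ of at least $Ws^j$ vertices with pairwise distinct traces, such that every vertex of $U_x$ lies in an input block or has a neighbor in $D_x\setminus X$.
\end{lemma}

\begin{proof}
Since $Z$ is dark, $(\ast)$ shows that vertices of $X$ that lie in input blocks and have different codes have different traces. This holds whether or not they lie in the same input block.

We use induction on $j$. For $j=0$, let $U_x$ consist of the $W$ vertices of a color that witnesses that the input block of $x$ is lit. Now let $j\geq1$. Call a gate block at $x$ \emph{violated} if it is lit, and either it belongs to an AND gate and has a dark predecessor, or it belongs to an OR gate and has two dark predecessors.

Suppose that some block $B$ at $x$ is violated, and let the color $i$ witness that it is lit. Let $U_x$ consist of the vertices $(B,c,i)$ with $c\in C_B$ nonzero. The masks of the arcs from the dark predecessors of $B$ cover $[2b_j]$, and these predecessors are contained in $D_x$. By $(\ast)$, the vertices of $U_x$ have pairwise distinct traces, and each has a neighbor in $D_x\setminus X$. By~\eqref{eq:bj}, we have $|U_x|=4^{b_j}-1\geq WA^j\geq Ws^j$.

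Suppose instead that no block at $x$ is violated. Set the $a$-th input of $\Phi$ to true if and only if the output block of the $a$-th child of $x$ is lit. By induction along a topological order of $\Phi$, every gate whose block at $x$ is lit evaluates to true. In particular the output is true, so at least $s$ children $y$ of $x$ have a lit output block. Let $U_x$ be the union of their sets $U_y$. These sets are disjoint, so $|U_x|\geq s\cdot Ws^{j-1}$.

It remains to compare the traces of $u\in U_y$ and $u'\in U_{y'}$ for $y\neq y'$. If $u$ has a neighbor in $D_y\setminus X$, then this vertex is not adjacent to $u'$, and the traces differ. The same holds with the roles exchanged. Otherwise $u$ and $u'$ lie in different input blocks. Then they have different codes, and hence different traces.
\end{proof}

\begin{lemma}\label{lem:lower}
We have $\nw(G)\geq Ws^d$.
\end{lemma}

\begin{proof}
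Consider any ordering of $V(G)$, and let $X$ be its longest prefix for which $Z$ is dark. One more vertex makes $Z$ lit. Hence, for some color $i$, the set $X$ contains $2^h-1$ of the vertices $(Z,c,i)$. If $R$ is dark, then these vertices have pairwise distinct traces by $(\ast)$, and so $\mu(X)\geq 2^h-1\geq WA^d\geq Ws^d$. If $R$ is lit, then Lemma~\ref{lem:lit} for the root gives $\mu(X)\geq Ws^d$.
\end{proof}

\subparagraph{Upper bound.}
We define a linear order $\prec$ on the blocks other than $Z$. Traverse $T$ in post-order, and at each node list its blocks in a topological order of $\Phi$. Every arc that is not incident with $Z$ points forward in $\prec$. Moreover, few blocks have an arc that passes any given position.

\begin{lemma}\label{lem:pending}
For every block $B\neq Z$, at most $N+dA$ blocks $B'\preceq B$ have a successor $B''\neq Z$ with $B\preceq B''$.
\end{lemma}

\begin{proof}
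Let $B$ be a block at the node $y$, and let $B''$ be a block at the inner node $x$. Both the blocks at $x$ and the blocks contained in $D_x$ form an interval of $\prec$. If $B'$ is a block at $x$, then $x=y$, which leaves at most $N$ choices for $B'$. Otherwise $B'$ is the output block of a child of $x$. Then $B\subseteq D_x$, so $x$ is $y$ or an ancestor of $y$. This leaves at most $d$ choices for $x$ and at most $dA$ choices for $B'$.
\end{proof}

\begin{lemma}\label{lem:upper}
Let $S=\max\{s,\sqrt A\}$. Then $\nw(G)+1\leq 4dh\,WsS^{d-1}$.
\end{lemma}

\begin{proof}
Fix a satisfying assignment of $\Phi$ of weight $s$. Call the root of $T$ \emph{active}, and call the $a$-th child of an active node active if the $a$-th input is true. There are $s^{d-j}$ active nodes of height $j$. A block is \emph{early} if it is the input block of an active leaf, or if it is the block of a true gate at an active inner node. All other blocks except $Z$ are \emph{late}. The output block of every active node is early. Consequently $R$ is early, all predecessors of an early AND block are early, and at least one predecessor of an early OR block is early.

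Order $V(G)$ block by block, with an arbitrary order inside each block. The early blocks come first, sorted by $\prec$. They are followed by $Z$, and then by the late blocks, sorted by $\prec$. Let $X$ be a prefix. The trace of a vertex $(B,c,i)\in X$ is determined by $B$, by $i$, and by the bits of $c$ in the masks of those arcs $B'\to B$ for which $B'\not\subseteq X$. We count the traces separately for each kind of block that meets $X$.
\begin{itemize}
\item The early input blocks have $hWs^d$ vertices in total, which bounds their number of traces.
\item Let $B$ be an early gate block at height $j$. All its early predecessors are contained in $X$. So at most $b_j$ bits of the code matter, and $B$ contributes at most $h2^{b_j}$ traces. There are at most $Ns^{d-j}$ such blocks.
\item If $Z$ meets $X$, then $R\subseteq X$, and $Z$ contributes at most $h$ traces.
\item Let $B'$ be a late block that meets $X$. Each of its predecessors is early, is equal to $Z$, or is late and precedes $B'$ in $\prec$. All of them are contained in $X$, so $B'$ contributes at most $h$ traces. These traces are empty unless some successor $B''$ of $B'$ is not contained in $X$. In that case $B''$ is late, and $B'\preceq B\preceq B''$ for the last block $B$ that meets $X$. By Lemma~\ref{lem:pending}, this happens for at most $N+dA$ blocks $B'$.
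\end{itemize}
Counting the empty trace once, we obtain
\[
\mu(X)+1\leq h\Bigl(Ws^d+\sum_{j=1}^d Ns^{d-j}2^{b_j}+N+dA+3\Bigr).
\]
Since $A\leq N$ and $W=N^3$, we have $N\sqrt{WA}\leq W$. With~\eqref{eq:bj} this gives
\[
Ns^{d-j}2^{b_j}\leq 2N\sqrt{WA^j}\,s^{d-j}\leq 2W(\sqrt A)^{j-1}s^{d-j}\leq 2WS^{d-1}.
\]
As $N\geq2$, we also have $N+dA+3\leq 4dN\leq dW$. Altogether $\mu(X)+1\leq hWS^{d-1}(s+3d)\leq 4dh\,WsS^{d-1}$.
\end{proof}

Lemmas~\ref{lem:widths}, \ref{lem:lower}, and~\ref{lem:upper} together prove part~(b) of Theorem~\ref{thm:reduction}.

\subparagraph{Cut-rank.}
For part~(c), order $V(G)$ block by block, starting with $Z$ and continuing according to $\prec$. This ordering does not depend on any assignment. Let $X$ be a prefix. Every edge between $X$ and its complement comes from a unique arc $B'\to B''$.

Consider first the edges whose end in $B'$ lies in $X$. For fixed $B'$, the matrix of these edges has at most $h$ distinct nonzero rows, one per color, and so it has rank at most $h$. It is nonzero only if $B'$ meets $X$ and has a successor that is not contained in $X$. By Lemma~\ref{lem:pending}, applied to the last block that meets $X$, this holds for at most $N+dA$ blocks besides $Z$. All remaining edges come from $R\to Z$, the only arc that points backward. Their matrix has at most $h$ distinct nonzero columns. Hence $X$ has cut-rank at most $h(N+dA+2)\leq 3dhN$.

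\subparagraph{Size and running time.}
The input blocks have $hWA^d$ vertices in total. There are $A^{d-j}$ nodes of height $j$, so by~\eqref{eq:bj} the gate blocks at each of the $d$ positive heights have at most $4hNWA^d$ vertices. The block $Z$ has at most $4hWA^d$ vertices. Thus $WA^d\leq n\leq hWA^d(5+4dN)\leq 9dh\,NWA^d$, which is part~(a). The blocks, codes, masks, and edges can all be listed in time polynomial in $n$. This completes the proof of Theorem~\ref{thm:reduction}.

\section{Hardness of Approximation}\label{sec:hardness}

We apply Theorem~\ref{thm:reduction} twice. In Section~\ref{sec:poly} the depth $d$ is large, and we obtain a polynomial gap. In Section~\ref{sec:np} we take $d=1$, and the reduction preserves approximation up to polylogarithmic factors.

\subsection{Polynomial Factors}\label{sec:poly}

\begin{theorem}\label{thm:main}
Let $\varepsilon>0$. Unless $\FPT=\WP$, no polynomial-time algorithm distinguishes $n$-vertex graphs $G$ with $\lcw(G)\leq n^{1/2+\varepsilon}$ from those with $\cw(G)\geq n^{1-\varepsilon}$. This holds even if $G$ comes with a rank-decomposition of width at most $n^\varepsilon$.
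\end{theorem}

\subparagraph{Creating a gap.}
We need circuits with $A$ inputs for which it is hard to decide whether the minimum weight is about $\sqrt A$ or about $A$. Their size may be a large power of $A$, because the depth $d$ will compensate for that.

\begin{lemma}\label{lem:gap}
Let $\Gamma$ be a circuit, let $t\geq1$, and let $q\geq\max\{t,7\}$ be a prime with $q^t\geq|\Gamma|$. In time $q^{\Oh(t)}$ one can construct a circuit $\Phi$ of size at most $q^{8t}$ with $q^2$ inputs such that
\[
\wt(\Gamma)\leq t\ \Longrightarrow\ \wt(\Phi)\leq tq
\qquad\text{and}\qquad
\wt(\Gamma)>t\ \Longrightarrow\ \wt(\Phi)\geq\frac{q^2}{4t}.
\]
\end{lemma}

\begin{proof}
Assign to the inputs $v$ of $\Gamma$ pairwise distinct polynomials $p_v$ of degree less than $t$ over $\F_q$. Any two of them agree in fewer than $t$ points. For $r\in\F_q^3$, define a hash function by
\[
f_r(v)=\bigl(p_v(r_1),p_v(r_2),p_v(r_3)\bigr)\in\F_q^3.
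\]
The circuit $\Phi$ has an input $x_{a,b}$ for each $(a,b)\in\F_q^2$, and it has the AND gates
\[
y_v=\bigwedge_{a\in\F_q}x_{a,p_v(a)}\quad\text{for each input $v$ of $\Gamma$,}\qquad z=\bigwedge_{(a,b)\in\F_q^2}x_{a,b}.
\]
For each $r\in\F_q^3$ and each tuple $\alpha=(\alpha_1,\ldots,\alpha_t)\in(\F_q^3)^t$, it contains a copy $\Gamma_{r,\alpha}$ of $\Gamma$. We say that $v$ is \emph{selected} in this copy if $f_r(v)\in\{\alpha_1,\ldots,\alpha_t\}$. Every input $v$ of the copy is turned into an AND gate with a single predecessor. This predecessor is $y_v$ if $v$ is selected, and $z$ otherwise. The output of $\Phi$ computes
\[
\bigwedge_{r}\ \bigvee_{\alpha}\ \Gamma_{r,\alpha},
\]
where each disjunction is realized by a binary tree of OR gates. The size is at most $q^2+q^t+1+q^{4t+3}+q^{3t+3}+1\leq 6q^{4t+3}\leq q^{8t}$.

Suppose that $\Gamma$ is satisfied by setting $v_1,\ldots,v_t$ to true, where repetitions are allowed. At most $tq$ true inputs of $\Phi$ suffice to make $y_{v_1},\ldots,y_{v_t}$ true. For every $r$, the copy $\Gamma_{r,\alpha}$ with $\alpha_i=f_r(v_i)$ is then true by monotonicity. Hence $\wt(\Phi)\leq tq$.

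Now suppose that $\wt(\Gamma)>t$, and consider an assignment for $\Phi$ of weight less than $q^2/(4t)$. It makes $z$ false. Let $Y$ be the set of all $v$ for which $y_v$ is true, and put $\ell=\lfloor q/t\rfloor\geq q/(2t)$. By inclusion-exclusion, any $\ell$ of the gates $y_v$ together read at least
\[
\ell q-t\binom{\ell}{2}\geq \ell\Bigl(q-\frac{t\ell}{2}\Bigr)\geq\frac{\ell q}{2}\geq\frac{q^2}{4t}
\]
inputs. Therefore $|Y|<q/t$. For a uniformly random $r$, two distinct elements of $Y$ have the same hash value with probability at most $(t/q)^3$. Some pair thus collides with probability at most $\frac12(q/t)^2(t/q)^3<1$, and so there is an $r$ for which $f_r$ is injective on $Y$. For this $r$ and any $\alpha$, at most $t$ elements of $Y$ are selected. Thus $\Gamma_{r,\alpha}$ evaluates $\Gamma$ on an assignment of weight at most $t$, and it is false. It follows that $\Phi$ is false.
\end{proof}

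\subparagraph{Reduction.}
To prove Theorem~\ref{thm:main}, we may assume that $\varepsilon<1/4$ is rational. Let $(\Gamma,t)$ with $t\geq1$ be an instance of the problem in Theorem~\ref{thm:wp}, and put $d=\lceil 20t/\varepsilon\rceil$. There is a computable integer $q_0=q_0(t,\varepsilon)$ such that all $q\geq q_0$ satisfy
\begin{equation}\label{eq:q}
q\geq(4t)^d,\qquad q\geq 9d\bigl(2+(24t+2d)\log q\bigr),\qquad q\geq(2d+33t)\log q.
\end{equation}
Let $q$ be the least prime that is at least $\max\{q_0,|\Gamma|^{1/t}\}$. Construct $\Phi$ by Lemma~\ref{lem:gap}, and then construct $G$ from $\Phi$ and $d$ by Theorem~\ref{thm:reduction}.

We have $A=q^2$, $N\leq q^{8t}$, and $W\leq q^{24t}$. Since $h\leq\log(4WA^d)\leq 2+(24t+2d)\log q$, the second condition in~\eqref{eq:q} gives $9dh\leq q$. Part~(a) of Theorem~\ref{thm:reduction} now yields
\[
q^{2d}\leq n\leq q^{2d+33t},
\]
and the third condition in~\eqref{eq:q} gives $\log n\leq q$.

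If $\wt(\Gamma)\leq t$, then both $\wt(\Phi)$ and $\sqrt A$ are at most $tq$. By part~(b),
\[
\lcw(G)\leq 4dh\,W(tq)^d\leq q^{d+24t+2}\leq q^{d+2d\varepsilon}\leq n^{1/2+\varepsilon}.
\]
If $\wt(\Gamma)>t$, then part~(b) and $2d\varepsilon\geq40t$ give
\[
\cw(G)\geq\frac{1}{\log n}\Bigl(\frac{q^2}{4t}\Bigr)^d\geq q^{2d-2}\geq q^{2d+33t-2d\varepsilon}\geq n^{1-\varepsilon}.
\]
In both cases, part~(c) provides a rank-decomposition of width at most $3dhN\leq q^{8t+1}\leq q^{2d\varepsilon}\leq n^\varepsilon$.

\subparagraph{Running time.}
By Bertrand's postulate, $q^t\leq(2q_0)^t+4^t|\Gamma|$. Moreover, $n\leq q^{2d+33t}\leq(q^t)^{40/\varepsilon+35}$. For fixed $\varepsilon$, the graph $G$ is therefore constructed in time $g(t)\cdot|\Gamma|^{\Oh(1)}$, where $g$ is computable and the exponent does not depend on $t$. A polynomial-time algorithm that separates the two cases would decide whether $\wt(\Gamma)\leq t$ within a time bound of the same form. By Theorem~\ref{thm:wp} this implies $\FPT=\WP$, which proves Theorem~\ref{thm:main}.

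\subparagraph{Consequences.}
The next corollary concerns algorithms that only estimate the width. It applies in particular to algorithms that return an expression.

\begin{corollary}\label{cor:ratio}
Let $0<\varepsilon<1/2$. Unless $\FPT=\WP$, no polynomial-time algorithm computes, for every $n$-vertex graph $G$, a number $\kappa\geq\cw(G)$ with
\[
\kappa\leq\max\bigl\{\,n^{1/2-\varepsilon}\cw(G),\ \ n^{\varepsilon/4}\cw(G)^{2-\varepsilon}\,\bigr\}.
\]
The same holds for linear clique-width.
\end{corollary}

\begin{proof}
Let $\delta=\varepsilon/16$. If the width is at most $n^{1/2+\delta}$, then the two terms are at most $n^{1-\varepsilon+\delta}$ and $n^{1-\varepsilon/4+2\delta}$, respectively. Both are smaller than $n^{1-\delta}$. If the width is at least $n^{1-\delta}$, then so is $\kappa$. Since $\cw\leq\lcw$, for either notion of width this separates the two cases of Theorem~\ref{thm:main} with $\delta$ in place of $\varepsilon$.
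\end{proof}

Padding extends the lower bound to all polynomial regimes of the parameter.

\begin{corollary}\label{cor:regimes}
Let $0<\alpha<1$, let $\beta=\min\{2\alpha,1\}$, and let $0<\varepsilon<\beta-\alpha$. Unless $\FPT=\WP$, no polynomial-time algorithm distinguishes $n$-vertex graphs $G$ with $\lcw(G)\leq n^\alpha$ from those with $\cw(G)\geq n^{\beta-\varepsilon}$.
\end{corollary}

\begin{proof}
For $\alpha>1/2$, apply Theorem~\ref{thm:main} with $\min\{\varepsilon,\alpha-1/2\}$ in place of $\varepsilon$. For $\alpha\leq1/2$, choose $\delta>0$ so small that there is a rational number $c$ with
\[
1<\frac{1/2+\delta}{\alpha}\leq c<\frac{1-\delta}{2\alpha-\varepsilon}.
\]
Take an $n$-vertex instance of Theorem~\ref{thm:main} for $\delta$, and add isolated vertices until there are $n'=\lceil n^c\rceil$ vertices. This changes neither width, because the new vertices can be created at the very end of an expression. We have $n^{1/2+\delta}\leq(n')^\alpha$, and for large $n$ also $n^{1-\delta}\geq(n')^{2\alpha-\varepsilon}$.
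\end{proof}

\subsection{Almost Polynomial Factors}\label{sec:np}

\begin{theorem}\label{thm:np}
For every $0<\varepsilon<1$, it is $\NP$-hard to approximate the clique-width of an $n$-vertex graph within a factor of $2^{(\log n)^{1-\varepsilon}}$. The same holds for linear clique-width.
\end{theorem}

\begin{proof}
Given a circuit $\Phi$ of size $N$, apply Theorem~\ref{thm:reduction} with $d=1$. Then $h=\Oh(\log N)$ and $n\leq 9hN^5$, so the construction takes polynomial time. We have
\[
\frac{W\wt(\Phi)}{\log n}\leq\cw(G)\leq\lcw(G)\leq 4hW\wt(\Phi).
\]
Suppose that $\kappa$ is at least one of the two widths and at most $\rho=2^{(\log n)^{1-\varepsilon}}$ times that width. Then $\kappa\log n/W$ lies between $\wt(\Phi)$ and $4h\rho\log n\cdot\wt(\Phi)$. Since $\log n=\Oh(\log N)$, the factor $4h\rho\log n$ is at most $2^{(\log N)^{1-\varepsilon/2}}$ for large $N$. The claim follows from Theorem~\ref{thm:ds}.
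\end{proof}

\section{Conclusion}\label{sec:conclusion}

We have shown that polynomial-time algorithms for clique-width must lose a factor of $n^{1/2-\varepsilon}$, unless $\FPT=\WP$. For graphs of clique-width $n^\alpha$ with $\alpha\geq1/2$, the trivial expression with $n$ labels is optimal up to a factor of $n^\varepsilon$ among those that can be guaranteed in polynomial time. Thus a basic ingredient of the algorithms for modular-width and treewidth, a computable decomposition of nearly optimal width, has no analogue for clique-width.

Our results do not exclude a polynomial-time algorithm that uses $k^{\Oh(1)}$ labels, or even $k^2(\log n)^{\Oh(1)}$ labels, on graphs of clique-width $k$. The exponent two is a natural limit of the construction. The trace of a vertex with respect to $X\cap Y$ is the union of its traces with respect to $X$ and to $Y$, and hence $\mu(X\cap Y)\leq\mu(X)\mu(Y)$. So if an OR gadget can be passed cheaply with either one of its predecessors, then it can be passed with neither at the square of that cost. Is there an algorithm that matches our lower bound?

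It would also be interesting to obtain a polynomial factor from $\Pt\neq\NP$ alone. By the proof of Theorem~\ref{thm:np}, it suffices to do so for the minimum weight of monotone circuits. Finally, our lower bounds apply only to algorithms that compute an expression or estimate its width. Which problems have adaptive algorithms for clique-width that work without one?

\begin{thebibliography}{99}
\small

\bibitem{ADF95} K.~R. Abrahamson, R.~G. Downey, and M.~R. Fellows. Fixed-parameter tractability and completeness IV: On completeness for W[P] and PSPACE analogues. \emph{Ann. Pure Appl. Logic} 73, 1995.

\bibitem{ABMP01} M.~Alekhnovich, S.~Buss, S.~Moran, and T.~Pitassi. Minimum propositional proof length is NP-hard to linearly approximate. \emph{J. Symb. Log.} 66, 2001.

\bibitem{AR08} M.~Alekhnovich and A.~A. Razborov. Resolution is not automatizable unless W[P] is tractable. \emph{SIAM J. Comput.} 38, 2008.

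\bibitem{Bonnet26} \'E.~Bonnet. Constant-factor hardness of treewidth and related parameters. arXiv:2612.04558, 2026.

\bibitem{BDPST26} \'E.~Bonnet, J.~Duron, M.~Pilipczuk, M.~Soko{\l}owski, and S.~Toru\'nczyk. Time-optimal APSP and matrix multiplication in classes of linear neighborhood complexity. arXiv:2608.25212, 2026.

\bibitem{BGKM26} \'E.~Bonnet, C.~Geniet, E.~J. Kim, and S.~Moon. Fast shortest path in graphs with sparse signed tree models and applications. arXiv:2602.16605, 2026.

\bibitem{CR05} D.~G. Corneil and U.~Rotics. On the relationship between clique-width and treewidth. \emph{SIAM J. Comput.} 34, 2005.

\bibitem{CDP19} D.~Coudert, G.~Ducoffe, and A.~Popa. Fully polynomial FPT algorithms for some classes of bounded clique-width graphs. \emph{ACM Trans. Algorithms} 15, 2019. arXiv:1707.05016.

\bibitem{CO00} B.~Courcelle and S.~Olariu. Upper bounds to the clique width of graphs. \emph{Discrete Appl. Math.} 101, 2000.

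\bibitem{DS04} I.~Dinur and S.~Safra. On the hardness of approximating label-cover. \emph{Inf. Process. Lett.} 89, 2004.

\bibitem{FHL08} U.~Feige, M.~Hajiaghayi, and J.~R. Lee. Improved approximation algorithms for minimum weight vertex separators. \emph{SIAM J. Comput.} 38, 2008.

\bibitem{FRRS09} M.~R. Fellows, F.~A. Rosamond, U.~Rotics, and S.~Szeider. Clique-width is NP-complete. \emph{SIAM J. Discrete Math.} 23, 2009.

\bibitem{FG06} J.~Flum and M.~Grohe. \emph{Parameterized Complexity Theory}. Springer, 2006.

\bibitem{FLPSW18} F.~V. Fomin, D.~Lokshtanov, S.~Saurabh, M.~Pilipczuk, and M.~Wrochna. Fully polynomial-time parameterized computations for graphs and matrices of low treewidth. \emph{ACM Trans. Algorithms} 14, 2018.

\bibitem{GMN17} A.~C. Giannopoulou, G.~B. Mertzios, and R.~Niedermeier. Polynomial fixed-parameter algorithms: A case study for longest path on interval graphs. \emph{Theor. Comput. Sci.} 689, 2017.

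\bibitem{Gurski06} F.~Gurski. Linear layouts measuring neighbourhoods in graphs. \emph{Discrete Math.} 306, 2006.

\bibitem{Johansson98} \"O.~Johansson. Clique-decomposition, NLC-decomposition, and modular decomposition: relationships and results for random graphs. \emph{Congr. Numer.} 132, 1998.

\bibitem{KS24} T.~Korhonen and M.~Soko{\l}owski. Almost-linear time parameterized algorithm for rankwidth via fully dynamic rankwidth. In \emph{STOC}, 2024. arXiv:2402.12364.

\bibitem{KN18} S.~Kratsch and F.~Nelles. Efficient and adaptive parameterized algorithms on modular decompositions. In \emph{ESA}, 2018. arXiv:1804.10173.

\bibitem{KN20} S.~Kratsch and F.~Nelles. Efficient parameterized algorithms for computing all-pairs shortest paths. In \emph{STACS}, 2020. arXiv:2001.04908.

\bibitem{Marx13} D.~Marx. Completely inapproximable monotone and antimonotone parameterized problems. \emph{J. Comput. Syst. Sci.} 79, 2013.

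\bibitem{NW94} N.~Nisan and A.~Wigderson. Hardness vs randomness. \emph{J. Comput. Syst. Sci.} 49, 1994.

\bibitem{OS06} S.~Oum and P.~Seymour. Approximating clique-width and branch-width. \emph{J. Comb. Theory Ser. B} 96, 2006.

\bibitem{Rao08} M.~Rao. Clique-width of graphs defined by one-vertex extensions. \emph{Discrete Math.} 308, 2008.

\bibitem{TCHP08} M.~Tedder, D.~G. Corneil, M.~Habib, and C.~Paul. Simpler linear-time modular decomposition via recursive factorizing permutations. In \emph{ICALP}, 2008.

\bibitem{Umans99} C.~Umans. Hardness of approximating $\Sigma_2^p$ minimization problems. In \emph{FOCS}, 1999.

\bibitem{Yamazaki18} K.~Yamazaki. Inapproximability of rank, clique, Boolean, and maximum induced matching-widths under small set expansion hypothesis. \emph{Algorithms} 11, 2018.

\end{thebibliography}

\end{document}
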